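\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\CP{\mathbb{CP}}
\def\eps{\varepsilon}
\def\EE{\mathcal E}
\def\GG{\mathcal G}
\def\SC{\mathcal S}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\medskip}

\begin{document}
\sloppy

\title{Ricci Solitons, Holomorphy Potentials, and Compact Five-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Compact Ricci solitons are Einstein in dimensions two and three, while
non-Einstein examples have long been known in dimension four and in all
dimensions above five. We settle the remaining case: every compact simply
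connected $5$-manifold whose second homology is torsion-free of rank at
least two carries infinitely many non-Einstein Ricci solitons.
\end{abstract}

Let $M$ be a smooth compact connected $n$-manifold without boundary. A
Riemannian metric $\hat g$ on $M$ is called a {\em Ricci soliton} if
\begin{equation}\label{soliton}
\Ric_{\hat g}+\Hess_{\hat g}f=\lambda\hat g
\end{equation}
for some function $f$ and some constant $\lambda$. By a theorem of Perelman
\cite{per}, these are all the compact self-similar solutions of the Ricci
flow. A soliton is Einstein exactly when $f$ is constant. Otherwise
$\lambda>0$, and we can rescale so that $\lambda=1$.

In which dimensions do non-Einstein solutions exist? Hamilton \cite{ham} and
Ivey \cite{ivey} showed that there are none if $n\leq 3$. Koiso \cite{koiso}
and Cao \cite{cao} found a K\"ahler example with $n=4$, and its products with
round spheres give examples for every $n\geq 6$. K\"ahler geometry has since
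supplied many more \cite{dw,wz}. The long-standing question
\cite[Problem 2.3]{fut} of whether there are any essentially non-K\"ahler
examples was recently answered by Buttsworth and Wood \cite{bw}, who
constructed a cohomogeneity-one soliton in dimension $8$, starting from a
numerical approximation.

This leaves dimension five, where there are no K\"ahler metrics, and where
the results of Hamilton and Ivey rule out non-Einstein products. Complete
non-compact examples with $\lambda>0$ do exist there \cite{ak}, but a
numerical search among compact cohomogeneity-one metrics \cite{dhw} produced
no new solitons, and to our knowledge no compact non-Einstein example has
been found. Our main result provides them in abundance.

\begin{main}\label{A}
Let $M$ be a smooth compact simply connected $5$-manifold for which
$H_2(M,\ZZ)$ is torsion-free and of rank at least $2$. Then $M$ admits
infinitely many mutually non-homothetic Ricci solitons that are not Einstein.
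They all have holonomy $SO(5)$.
\end{main}

By Barden's classification \cite{barden}, these manifolds are the connected
sums of two or more $S^3$-bundles over $S^2$. The opening question therefore
has a simple answer:

\begin{main}\label{B}
A compact non-Einstein Ricci soliton of dimension $n$ exists if and only if
$n\geq 4$.
\end{main}

The examples also show that, even on a fixed $5$-manifold, there is no gap
between solitons and Einstein metrics in terms of the size of the potential.

\begin{main}\label{C}
Each manifold in Theorem \ref{A} carries solutions $(\hat g_N,f_N)$ of
\eqref{soliton} with $\lambda=1$, indexed by all large integers $N$ of one
parity, such that
$$\Vol(M,\hat g_N)\leq \frac CN\qquad\mbox{and}\qquad
0<\max f_N-\min f_N\leq\frac CN~.$$
\end{main}

Our first step resembles LeBrun's construction \cite{leb} of Einstein-Maxwell
metrics on $\CP_1\times\CP_1$. He couples Einstein's equations to a matter
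field, and uses the Bianchi identity to reduce part of the system to a scalar
equation. He then finds solutions that branch off from a product of round
spheres, with a conformal factor governed by a {\em holomorphy potential} $t$
of one factor $\CP_1$. We work on $\CP_1\times S^3$. A conformal
change turns \eqref{soliton} into an Einstein equation coupled to a scalar
field. This belongs to a family of such systems depending on a parameter
$\mu$, and solitons are the solutions with $\mu=2$. A curve of solutions, with
scalar field close to $yt$, branches off from the Einstein product metric, and
along it
$$\mu=2+{\textstyle\frac35}y^2+O(y^3).$$
The curve thus touches the soliton equation only at $y=0$, in agreement with
the rigidity theorem of Sun and Zhu \cite{sz}; see also \cite{kro,ps}.

We then push this parabola down by changing the topology. We divide
$\CP_1\times S^3$ by a subgroup $\ZZ_N$ of a freely acting circle, and replace
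neighborhoods of some of the resulting short orbits by Riemannian black holes.
An identity for the holomorphy potential shows that this lowers $\mu$,
provided that the circle turns $\CP_1$ fast enough. The lowered curve must
then cross $\mu=2$ at some $y>0$.

Several ingredients of this second step have a history. Riemannian black holes
were used to close off circles by Anderson \cite{and}, and periodic arrays of
them appear in Ozuch's recent Einstein $4$-manifolds \cite{ozu}. The principle
that a small black hole must lie on a geodesic is classical; for a Lorentzian
gluing theorem, see Hintz \cite{hintz}. Our way of solving the equations
modulo an obstruction, and then computing the obstruction, follows the pattern
of \cite{biq,gv}.

\section{Preliminaries}\label{prelim}

We write $\Delta=\tr\Hess$ on functions, $\delta=-\mathrm{div}$, and
$\delta^*$ for the formal adjoint of $\delta$, which is the symmetrized
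covariant derivative of $1$-forms. Vector fields are identified with $1$-forms
when convenient. We begin with the conformal reformulation of
\eqref{soliton}, known to physicists as passing to the Einstein frame.

\begin{prop}\label{frame}
Suppose that a metric $g$ and a function $w$ on a $5$-manifold satisfy
$$\Ric_g={\textstyle\frac34}\,dw^2+(1-w)e^wg,\qquad \Delta_g w+2we^w=0.$$
Then $\hat g=e^wg$ and $f=\frac32w$ solve \eqref{soliton} with $\lambda=1$.
\end{prop}
\begin{proof}
The conformal transformation rules \cite[1.159]{bes} give
\begin{align*}
\Ric_{\hat g}&=\Ric_g-{\textstyle\frac32}\Hess w+{\textstyle\frac34}dw^2
-({\textstyle\frac12}\Delta w+{\textstyle\frac34}|dw|^2)g,\\
\Hess_{\hat g}f&={\textstyle\frac32}\Hess w-{\textstyle\frac32}dw^2
+{\textstyle\frac34}|dw|^2g.
\end{align*}
The sum is $\Ric_g-\frac34dw^2-\frac12(\Delta w)g=e^wg$.
\end{proof}

Now introduce a parameter $\mu$, and write $w=y\psi$, where $y$ is a constant.
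Put
$$U_\mu(w)=1+\frac\mu2\Big[(1-w)e^w-1\Big]=1-\frac\mu4w^2+O(w^3),$$
and define
\begin{align*}
\EE&=\Ric_g-{\textstyle\frac34}y^2d\psi^2-U_\mu(y\psi)g,\\
\GG&=\EE-{\textstyle\frac12}(\tr_g\EE)g,\\
\SC&=\Delta_g\psi+\mu\psi e^{y\psi}.
\end{align*}
We will study the system
\begin{equation}\label{system}
\EE=0,\qquad \SC=0.
\end{equation}
If $y=0$, it says that $g$ is Einstein and that $\psi$ is an eigenfunction
with eigenvalue $\mu$. If $\mu=2$, it produces a soliton by Proposition
\ref{frame}. Since $U_\mu'(w)=-\frac\mu2we^w$, the contracted Bianchi identity
gives
\begin{equation}\label{bianchi}
\delta_g\GG={\textstyle\frac34}y^2\,\SC\,d\psi
\end{equation}
for all $g$, $\psi$, $\mu$ and $y$. This lets us add a gauge-fixing term at no
cost.

\begin{lem}\label{gauge}
On a compact $5$-manifold, suppose that $\SC=0$ and $\GG+\delta_g^*\omega=0$
for some $1$-form $\omega$. Then $\delta^*_g\omega=0$, and \eqref{system} holds.
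\end{lem}
\begin{proof}
By \eqref{bianchi}, $\GG$ is $L^2$-orthogonal to $\delta_g^*\omega$, so both
vanish. In dimension $5$, $\GG=0$ implies $\EE=0$.
\end{proof}

Recall \cite[1.174]{bes} that the linearized Ricci tensor is
\begin{equation}\label{ricprime}
\Ric'h={\textstyle\frac12}\Delta_Lh-\delta^*\delta h-{\textstyle\frac12}\Hess\tr h,
\end{equation}
where $\Delta_L=\nabla^*\nabla+\cdots$ is the Lichnerowicz Laplacian. Given a
metric $g$ and a constant $c$, put $Eh=\Ric'h-ch$ and
\begin{align}
Lh&=Eh-{\textstyle\frac12}(\tr Eh)g+\delta^*\delta h\label{L}\\
&={\textstyle\frac12}\Delta_Lh-ch-{\textstyle\frac12}\Hess\tr h
-{\textstyle\frac12}(\delta\delta h)g
+{\textstyle\frac12}(\Delta\tr h+c\tr h)g.\nonumber
\end{align}
The second expression shows that $L$ is formally self-adjoint. If $\Ric_g=cg$,
the Bianchi identity gives
\begin{equation}\label{divL}
\delta Lh=\delta\delta^*(\delta h).
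\end{equation}
Moreover, $L$ is elliptic. Indeed, if its symbol at a covector $\zeta\neq0$
kills $h$, then the flat case of \eqref{divL} gives $h(\zeta,\cdot)=0$.
Equation \eqref{ricprime} then gives $|\zeta|^2h+(\tr h)\zeta\otimes\zeta=0$.
Contracting with $\zeta$ yields $\tr h=0$, and hence $h=0$.

\section{Deforming the Product Metric}\label{product}

Let $X=\CP_1\times S^3$ carry the metric $g_0=g_1+g_2$, where
$$g_1=\frac{dt^2}{1-t^2}+(1-t^2)\,d\theta^2$$
and $g_2$ is the metric of the sphere $|z_1|^2+|z_2|^2=2$ in $\CC^2$. Then
$\Ric=g_0$, and on $X$ we use the operators $E$ and $L$ with $c=1$. The
function $t$ is a holomorphy potential for the rotation of $\CP_1$, and
satisfies
\begin{equation}\label{potential}
\Hess t=-tg_1,\qquad |dt|^2=1-t^2,\qquad\Delta t=-2t.
\end{equation}
Let $\Delta'_h$ denote the derivative of $\Delta_g$ at $g_0$ in the direction
$h$. The next identity expresses the first variation of the eigenvalue $2$ in
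terms of the failure of the Einstein equation. Both of the signs on which our
construction depends will be read off from it.

\begin{lem}\label{shift}
Every symmetric $2$-tensor $h$ on $X$, smooth or distributional, satisfies
$$-\int_Xt\,\Delta_h't~d\mu=\frac12\int_X(1-t^2)\,\langle g_1,Eh\rangle~d\mu .$$
\end{lem}
\begin{proof}
We have $\Delta_h't=-\langle h,\Hess t\rangle+\langle\delta h+\frac12d\tr h,dt\rangle$.
After integration by parts, the left-hand side is
$$\int_X\big\langle h,\,-dt^2+{\textstyle\frac12}(1-3t^2)g_0\big\rangle\,d\mu.$$
Now set $v=1-t^2$. By \eqref{potential}, $\Hess v=-2dt^2+2t^2g_1$ and
$\Delta v=6t^2-2$. Since $g_1$ is parallel and $\delta(vg_1)=-dv$, equation
\eqref{ricprime} shows that the formal adjoint of $E$ sends $vg_1$ to
$$(-{\textstyle\frac12}\Delta v-v)g_1+\Hess v-{\textstyle\frac12}(\Delta v)g_0
=-2dt^2+(1-3t^2)g_0.$$
The claim follows.
\end{proof}

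The circle action
\begin{equation}\label{action}
e^{i\alpha}\cdot(t,\theta,z_1,z_2)=(t,\theta+3\alpha,e^{i\alpha}z_1,e^{i\alpha}z_2)
\end{equation}
on $X$ is free, and its generator $\xi$ has $|\xi|^2_{g_0}=11-9t^2$. The
quotient $B$ is the third Hirzebruch surface.

Fix an integer $k\geq1$. All constants below may depend on $k$. Let $\Gamma$
be the compact group of isometries of $X$ generated by the circle
\eqref{action}, the circle $z_2\mapsto e^{i\beta}z_2$, the rotation
$\theta\mapsto\theta+2\pi/k$, and the involution
$$\iota(t,\theta,z_1,z_2)=(t,-\theta,\bar z_1,\bar z_2).$$
Also fix a smooth odd function $\varphi(t)\not\equiv0$, supported in
$|t|>\frac34$, with $t\varphi\geq0$, and set
$$\ell(\phi)=\int_X\phi\,\varphi~d\mu_{g_0}.$$
Thus $\ell(t)>0$ and $\ell(1)=0$.

\begin{lem}\label{outer}
The linear map
$$(h,\phi,m)\longmapsto\Big(Lh,\ (\Delta+2)\phi+\Delta_h't+mt,\ \ell(\phi)\Big)$$
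is an isomorphism $C^{2,1/2}\times C^{2,1/2}\times\RR\to
C^{0,1/2}\times C^{0,1/2}\times\RR$ of spaces of $\Gamma$-invariant sections.
\end{lem}
\begin{proof}
The eigenvalues of $-\Delta$ on $X$ begin with $0,\frac32,2$. The eigenfunctions
for $2$ are the first spherical harmonics of $\CP_1$, and only the multiples
of $t$ are $\Gamma$-invariant. Hence
$(\phi,m)\mapsto((\Delta+2)\phi+mt,\ell(\phi))$ is an isomorphism. As $L$ is
elliptic and self-adjoint, it remains to show that $L$ is injective.

If $Lh=0$, then $\delta h$ is a Killing field by \eqref{divL}. A divergence is
orthogonal to all Killing fields, so $\delta h=0$, and therefore $Eh=0$. The
trace of this equation reads $-\Delta\tr h=\tr h$. Thus $\tr h=0$, and
$\Delta_Lh=2h$.

Now $\Delta_L$ preserves the splitting
$$\odot^2T^*X=\RR g_1\oplus\RR g_2\oplus\odot^2_0T^*\CP_1\oplus\odot_0^2T^*S^3
\oplus(T^*\CP_1\otimes T^*S^3).$$
On the last three summands it equals $\nabla^*\nabla+4$, $\nabla^*\nabla+3$ and
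$\nabla^*\nabla+2$ respectively, and the last summand has no non-zero parallel
section. So $h=v_1g_1+v_2g_2$, where the $v_j$ are first spherical harmonics of
$\CP_1$. Then $\delta h=0$ forces $v_1=0$, and $\tr h=0$ forces $v_2=0$.
\end{proof}

\begin{prop}\label{branch}
For small $|y|$ there is a smooth family $(g_y,\psi_y,\mu_y)$ of
$\Gamma$-invariant solutions of \eqref{system} on $X$, equal to $(g_0,t,2)$ at
$y=0$, such that $\ell(\psi_y)=\ell(t)$ and
$$\mu_y=2+{\textstyle\frac35}y^2+O(y^3).$$
\end{prop}
\begin{proof}
Put $(g,\psi,\mu)=(g_0+h,t+\phi,2+m)$, and consider the equations
$$\GG+\delta_g^*\delta_{g_0}h=0,\qquad\SC=0,\qquad\ell(\phi)=0.$$
Their linearization at the origin, for $y=0$, is the map of Lemma \ref{outer}.
The implicit function theorem and elliptic regularity give a smooth family of
solutions, and these solve \eqref{system} by Lemma \ref{gauge}.

Since $\EE=\Ric_g-g+O(y^2)$, we can write
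\begin{gather*}
g_y=g_0+y^2h_2+O(y^3),\qquad \psi_y=t+y\phi_1+y^2\phi_2+O(y^3),\\
\mu_y=2+m_1y+m_2y^2+O(y^3).
\end{gather*}
Expanding \eqref{system} gives $Eh_2=\frac34dt^2-\frac12t^2g_0$ and
\begin{align}
(\Delta+2)\phi_1+m_1t+2t^2&=0,\label{first}\\
(\Delta+2)\phi_2+\Delta'_{h_2}t+m_2t+m_1(\phi_1+t^2)+4t\phi_1+t^3&=0.\label{second}
\end{align}
Let brackets denote averages over $X$, and recall that $t$ is uniformly
distributed on $[-1,1]$. Multiplying \eqref{first} by $t$ and averaging gives
$m_1=0$. Since $\ell(\phi_1)=0$, it follows that $\phi_1=\frac12(t^2-1)$. By
Lemma \ref{shift},
$$-[t\Delta'_{h_2}t]
={\textstyle\frac12}\big[{\textstyle\frac34}(1-t^2)^2-t^2(1-t^2)\big]
={\textstyle\frac12}({\textstyle\frac6{15}-\frac2{15}})={\textstyle\frac2{15}}.$$
Multiplying \eqref{second} by $t$ and averaging now gives
$-\frac2{15}+\frac13m_2-\frac4{15}+\frac15=0$. Hence $m_2=\frac35$.
\end{proof}

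\section{The Riemannian Black Hole}\label{hole}

The Riemannian Schwarzschild-Tangherlini metric \cite{tang} is
$$g_Z=V^2d\tau^2+(1+R^{-2})^2|dx|^2,\qquad V=\frac{R^2-1}{R^2+1},$$
where $x\in\RR^4$, $R=|x|\geq1$ and $\tau\in\RR/4\pi\ZZ$. Collapsing the
$\tau$-circles along the {\em horizon} $R=1$ makes this a smooth complete
Ricci-flat metric on $Z=\RR^2\times S^3$. We can also write
$$g_Z=V^2d\tau^2+dl^2+\varrho^2g_S,\qquad\varrho=R+R^{-1},$$
where $l$ is the distance from the horizon and $g_S$ is the unit metric on
$S^3$. Primes will denote $l$-derivatives in this section. A statement
$T=O(R^{-\beta})$ includes the bounds $|\nabla^jT|\leq C_jR^{-\beta-j}$.

At infinity, $g_Z$ differs from $g_E=d\tau^2+|dx|^2$ by $H_0+O(R^{-4})$, where
$$H_0=R^{-2}(2|dx|^2-4d\tau^2).$$
With respect to $g_E$, this tensor satisfies $\delta H_0+\frac12d\tr H_0=0$.
Since $\Delta R^{-2}=-4\pi^2\boldsymbol\delta_0$ on $\RR^4$, where
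$\boldsymbol\delta_0$ is the Dirac measure, \eqref{ricprime} gives
\begin{equation}\label{source}
\begin{aligned}
\Ric'H_0&=4\pi^2(g_E-3d\tau^2)\,\boldsymbol\delta_0,\\
\Ric'H_0-{\textstyle\frac12}(\tr\Ric'H_0)g_E&=-12\pi^2d\tau^2\,\boldsymbol\delta_0
\end{aligned}
\end{equation}
as distributions on flat space.

Let $L_Z$ be the operator \eqref{L} of $g_Z$, with $c=0$. Translating the
black hole produces elements of its kernel, as follows. The functions
$x_j^*=F(R)x_j/R$ are harmonic if $(V\varrho^3F')'=3V\varrho F$, or
equivalently if
$$\frac{d}{dR}\Big[R^3(1-R^{-4})\frac{dF}{dR}\Big]=3R(1-R^{-4})F.$$
A solution that is smooth and positive at the horizon has $F'>0$ for $l>0$.
Infinity is a regular singular point with exponents $1$ and $-3$, so we can
normalize this solution so that $F=R+O(R^{-1})$. Then
$\nabla x_j^*=\partial_{x_j}+O(R^{-2})$, and
$$\kappa_j=\Hess x_j^*=O(R^{-3})$$
is a trace-free, divergence-free Lie derivative of $g_Z$. Hence
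$L_Z\kappa_j=0$. Moreover
\begin{equation}\label{dipole}
\kappa_j(\partial_\tau,\partial_\tau)={\textstyle\frac12}\langle dV^2,dx_j^*\rangle
=4x_jR^{-4}+O(R^{-5}),
\end{equation}
and this function is non-zero wherever $l>0$ and $x_j\neq0$.

The next result is a linearized form of black-hole uniqueness
\cite{gis,israel}; a closely related statement was obtained by Kodama
\cite{kodama} by separating variables. We give a direct proof, using Israel's
device of taking $V$ as a coordinate.

\begin{prop}\label{inner}
Let $h$ be a $\partial_\tau$-invariant symmetric $2$-tensor on $Z$ with
$L_Zh=0$ and $|h|\leq C/R$. Then $h$ is a linear combination of
$\kappa_1,\ldots,\kappa_4$.
\end{prop}
\begin{proof}
Rescaled Schauder estimates, applied after unwrapping the $\tau$-circle, give
$h=O(R^{-1})$. By \eqref{divL} and an integration by parts,
$\delta h=O(R^{-2})$ is a Killing field. Its squared norm is subharmonic and
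tends to zero, so $\delta h=0$. Hence $\Ric'h=0$. It follows that $\tr h$ is
harmonic, and so vanishes, and then that $\Delta_Lh=0$.

The components of $h$ therefore have Euclidean Laplacian $O(R^{-5})$. The usual
expansion in decaying harmonic functions on $\RR^4$ gives
$h=R^{-2}P+O(R^{-5/2})$ for a constant matrix $P$. Now $\delta h=0$ forces $P$
to be a multiple of $d\tau^2$, and $\tr h=0$ forces $P=0$. The Euclidean
Laplacian of $h$ is thus $O(R^{-13/2})$, and so $h=R^{-4}Q(x)+O(R^{-7/2})$,
where $Q$ is linear in $x$. By \eqref{dipole}, after subtracting a combination
of the $\kappa_j$ we may assume that
$$h=O(R^{-3}),\qquad h(\partial_\tau,\partial_\tau)=O(R^{-7/2}).$$
We must show that $h$ now vanishes. It suffices to find a smooth vector field
$Y=O(R^{-1/2})$ with $h=\mathcal L_Yg_Z$, because $\delta h=0$ and an
integration by parts then give $\int|h|^2=0$. The parts of $h$ that are odd and
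even under $\tau\mapsto-\tau$ satisfy the same hypotheses, so we treat them
separately. We will use the facts that smooth invariant functions on $Z$ are
smooth in $l^2$, and that an invariant symmetric tensor is a multiple of the
metric on each plane normal to the horizon.

If $h$ is odd, these facts show that $h=2V^2d\tau\odot A$ for a smooth invariant
$1$-form $A=O(R^{-3})$ with $A(\partial_\tau)=0$. The mixed components of
$\Ric'h=0$ form the Kaluza-Klein Maxwell equation $\delta(V^2dA)=0$. Pairing
with $A$ gives $dA=0$. Hence $A=d\beta$ with $\beta=O(R^{-2})$, and we can take
$Y=\beta\partial_\tau$.

Now let $h$ be even. The vector field
$$Y_1=\frac{h(\partial_\tau,\partial_\tau)}{|\nabla V^2|^2}\,\nabla V^2=O(R^{-1/2})$$
is smooth, and $h_1=h-\mathcal L_{Y_1}g_Z$ annihilates $\partial_\tau$. Define a
field $Y_2$ tangent to the $3$-spheres by integrating
$$\varrho^2g_S(Y_2',\cdot)=h_1(\partial_l,\cdot)|_{TS^3}$$
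inward from infinity. Then $Y_2=O(R^{-1/2})$, and $Y_2$ is smooth because the
right-hand side is odd in $l$. We are left with
$$h-\mathcal L_{Y_1+Y_2}g_Z=2n\,dl^2+\varrho^2\sigma=O(R^{-3/2}),$$
where $n$ is a function and $\sigma(l)$ is a symmetric tensor on $(S^3,g_S)$.
Since the left-hand side is smooth and annihilates $\partial_\tau$, the function
$n$ vanishes on the horizon.

For a metric $\mathsf N^2dl^2+\gamma_l$ whose slices have shape operator
$\mathsf A$, mean curvature $\mathsf H$ and unit normal $\nu$, the normal, mixed
and tangential parts of the Ricci tensor are
$$-\nu\mathsf H-|\mathsf A|^2-\frac{\Delta_\gamma\mathsf N}{\mathsf N},\qquad
\mathrm{div}\,\mathsf A-d\mathsf H,\qquad
\Ric_\gamma-\frac{\mathsf A'}{\mathsf N}-\mathsf{HA}-\frac{\Hess_\gamma\mathsf N}{\mathsf N}.$$
We linearize these expressions with $\mathsf N=1+n$ and
$\gamma_l=V^2d\tau^2+\varrho^2(g_S+\sigma)$. The $\tau\tau$ equation says that
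$V'\varrho^3\det(g_S+\sigma)^{1/2}/\mathsf N$ is independent of $l$. So is
$\frac12\tr\sigma-n$, therefore, and by decay $\tr\sigma=2n$. The variations of
$\mathsf H$ and $|\mathsf A|^2$ are then
$$-n\mathsf H+n'\qquad\mbox{and}\qquad-2n|\mathsf A|^2+2\frac{\varrho'}{\varrho}n',$$
where the background satisfies $\mathsf H=V'/V+3\varrho'/\varrho$ and
$\mathsf H'+|\mathsf A|^2=0$. The normal equation thus becomes
$$n''-\frac{(V\varrho)'}{V\varrho}\,n'+\varrho^{-2}\Delta_Sn=0.$$
Since $n$ vanishes at $l=0$ and at infinity, the maximum principle gives
$n\equiv0$, and hence $\tr\sigma=0$.

The mixed equation now reads $\delta_S\sigma'=0$, so $\delta_S\sigma=0$ by
decay. On trace-free tensors, the unit $3$-sphere has
$\Delta_L=\nabla^*\nabla+6$. The tangential equation is therefore
$$(V\varrho^3\sigma')'=V\varrho\,(\nabla^*\nabla\sigma+2\sigma).$$
Pair this with $\sigma$ and integrate over $[0,\infty)\times S^3$. The boundary
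term vanishes at $l=0$, and is $O(R^{-1})$ at infinity. Hence $\sigma=0$, and we
can take $Y=Y_1+Y_2$.
\end{proof}

\section{The Gluing Construction}\label{gluing}

The construction depends on a large integer $N$, a small number $y$, and a
latitude $a\in[-\frac12,\frac12]$. All constants are independent of these
parameters.

Let $q\in B$ be the image of the point $(t,\theta,z_1,z_2)=(a,0,\sqrt2,0)$. Its
$\Gamma$-orbit consists of $k$ points, and we let $\mathscr C\subset X$ be the
union of the $k$ circles above them. Write
$$g_y=g_B+u^2\eta^2,\qquad u=|\xi|_{g_y},\qquad\eta(\xi)=1.$$
The stabilizer of $q$ splits $T_qB$ orthogonally as
$\RR\partial_t\oplus\RR\partial_\theta\oplus\CC$, where $\CC$ is the
$z_2$-plane. Choose $g_B$-normal coordinates $\hat x\in\RR^4$ at $q$ adapted to
this splitting, with $\partial_1=\partial/\partial\hat x_1$ a positive multiple
of $\partial_t$ at $q$. Trivialize the circle bundle by radial parallel transport
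from the given point, and let $\hat\tau$ be $u(q)$ times the fiber angle. Put
$r=|\hat x|$. On a tube $r\leq r_0$ we then have
$$g_y=\hat g_E+\gamma,\qquad\hat g_E=d\hat\tau^2+|d\hat x|^2,$$
where $\gamma$ has uniformly bounded derivatives and vanishes at $r=0$. Here
$r_0$ is fixed so small that the $k$ tubes around $\mathscr C$ are disjoint and
lie in $|t|<\frac34$. The stabilizer of $q$ acts by translating $\hat\tau$, by
rotating $(\hat x_3,\hat x_4)$, and by
$$\iota(\hat\tau,\hat x)=(-\hat\tau,\hat x_1,-\hat x_2,\hat x_3,-\hat x_4).$$
We describe everything on this tube, and use $\Gamma$ to copy it to the others.

Let $X_N$ be the quotient of $X$ by the subgroup $\ZZ_N$ of the circle
\eqref{action}. On $X_N$, the coordinate $\hat\tau$ has period $4\pi\eps$, where
$$\eps=\frac{u(q)}{2N}.$$
Let $M=M_{k,N}$ be obtained from $X_N$ by deleting the regions $r<\eps$ and
collapsing the circle orbits along $r=\eps$. The substitution
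$(\hat\tau,\hat x)=\eps(\tau,x)$ identifies what remains of each tube with the
region $R\leq r_0/\eps$ of $Z$. This makes $M$ a smooth compact manifold on which
$\Gamma$ acts. Among the combinations of the $\kappa_j$, only the multiples of
$\kappa:=\kappa_1$ are invariant under the stabilizer of $q$.

Fix a smooth cutoff function $\chi$ with values in $[0,1]$, equal to $1$ on
$[0,\frac34]$ and to $0$ on $[1,\infty)$. Our approximate solution is
$(g_y,\psi_y)$ outside the tubes, and
\begin{align*}
\bar g&=\hat g_E+\chi(r/r_0)\,(\eps^2g_Z-\hat g_E)+\big(1-\chi(r/4\eps)\big)\gamma,\\
\bar\psi&=\psi_y(q)+\big(1-\chi(r/4\eps)\big)\big(\psi_y-\psi_y(q)\big)
\end{align*}
inside them. In particular, $\bar g=\eps^2g_Z$ where $R\leq3$.

Extend $r$ to $M$ by setting $r=r_0$ outside the tubes. After unwrapping the short
circle where necessary, the metric $r(p)^{-2}\bar g$ has uniformly bounded
geometry on a ball of fixed radius about any point $p$. For a $\Gamma$-invariant
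tensor $T$, let $\|T\|_{j,\beta}$ be the corresponding weighted $C^{j,1/2}$ norm.
Thus it controls $r^{\beta+i}|\nabla^iT|_{\bar g}$ for $i\leq j$, together with
$r^{\beta+j+1/2}$ times the local H\"older seminorm of $\nabla^jT$.

\begin{lem}\label{error}
The triple $(\bar g,\bar\psi,\mu_y)$ satisfies
$\|\GG\|_{0,3}+\|\SC\|_{0,3}\leq C\eps^2$.
\end{lem}
\begin{proof}
Where $r\leq4\eps$, we have $\eps^{-2}\bar g=g_Z+O(\eps)$ and
$\bar\psi=\psi_y(q)+O(\eps)$, with all derivatives on $Z$. So $\EE$ and $\SC$
have $\bar g$-norm $O(\eps^{-1})$ there.

Where $4\eps\leq r\leq\frac34r_0$, we have $\bar g=\hat g_E+\gamma_Z+\gamma$,
with $\gamma_Z=O(\eps^2r^{-2})$ and $\gamma=O(r)$. Both $\hat g_E$ and
$\hat g_E+\gamma_Z$ are Ricci-flat. Hence $\Ric_{\bar g}-\Ric_{g_y}$ is a mixed
second difference in $\gamma_Z$ and $\gamma$, and is
$O(r^{-2}\cdot\eps^2r^{-2}\cdot r)$. We also have
$(\Delta_{\bar g}-\Delta_{g_y})\psi_y=O(\eps^2r^{-3})$, and the other terms of
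\eqref{system} change by $O(\eps^2r^{-2})$.

Elsewhere, $\bar g-g_y=O(\eps^2)$. In each region the error is thus
$O(\eps^2r^{-3})$, and each derivative costs at most a factor $C/r$.
\end{proof}

To allow for the translation mode, let $K$ be the multiple of $\chi(R/2)\kappa$
with $\int_Z\langle K,\kappa\rangle\,d\mu_{g_Z}=1$. We view $K$ as a
$\Gamma$-invariant tensor on $M$. Our unknown is a $\Gamma$-invariant quadruple
$v=(h,\phi,m,b)$, with $m,b\in\RR$, and we put
$$g=\bar g+h,\qquad\psi=\bar\psi+\phi,\qquad\mu=\mu_y+m,\qquad\omega=\delta_{\bar g}h.$$
Define
$$\mathscr F(v)=\Big(\GG+\delta_g^*\omega-b\eps^{-1}K,\ \ \SC,\ \ \ell(\phi),\ \
\eps^{-1}\!\int_Z\langle h,K\rangle_{g_Z}d\mu_{g_Z}\Big),$$
where $\ell(\phi)$ is computed by lifting $\phi$ to $\{|t|>\frac34\}\subset X$.
We use the norm $\|v\|=\|h\|_{2,1}+\|\phi\|_{2,1}+|m|+|b|$ on the domain, and
the norm $\|\cdot\|_{0,3}$ on the first two factors of the target. The powers of
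$\eps$ have been chosen so that $D=D\mathscr F(0)$ is uniformly bounded.

\begin{lem}\label{linear}
If $|y|$ is small enough and $N$ is large enough, then $D$ is invertible, with
$\|D^{-1}\|\leq C$.
\end{lem}
\begin{proof}
Up to lower-order terms, $D$ is the self-adjoint elliptic operator
$L\oplus\Delta$, bordered by two rows and two columns. It therefore has index
zero, and it suffices to prove that $\|v\|\leq C\|Dv\|$. If this fails, there is
a sequence with $N\to\infty$, $y\to0$, $a$ convergent, $\|v\|=1$ and $\|Dv\|\to0$.
By the Schauder estimates, it is enough to show that $m$, $b$ and
$\sup r(|h|+|\phi|)$ tend to zero along a subsequence. We pass to subsequences
freely, and take limits in $C^2_{\rm loc}$.

Away from $\mathscr C$, the lifts of $(h,\phi,m)$ converge to an invariant
solution, on $X-\mathscr C$, of the homogeneous equations of Lemma \ref{outer},
with $|h|+|\phi|\leq C/r$. Because $\mathscr C$ has codimension $4$, cutting off a
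test section at $r=\rho$ creates an error $O(\rho)$. The limit is thus a weak
solution on $X$, and so vanishes. Hence $m\to0$, and $(h,\phi)\to0$ wherever $r$
is bounded below.

On compact subsets of $Z$, the data $(\eps^{-1}h,\eps\phi,b)$ converge to a limit
$(h_Z,\phi_Z,b_Z)$, with $h_Z$ and $\phi_Z$ both $O(R^{-1})$. The lower-order terms
scale away, leaving
$$L_Zh_Z=b_ZK,\qquad\Delta\phi_Z=0,\qquad\int_Z\langle h_Z,K\rangle\,d\mu=0.$$
Pair the first equation with $\kappa$. The boundary terms are $O(R^{-2})$, so
$b_Z=0$. Proposition \ref{inner} and invariance make $h_Z$ a multiple of $\kappa$,
and the last equation makes it zero. Also $\phi_Z=0$ by the maximum principle.
Hence $b\to0$, and $r(|h|+|\phi|)\to0$ wherever $r/\eps$ is bounded.

Finally, suppose that $r(|h|+|\phi|)$ stays bounded below at points where $r\to0$
and $r/\eps\to\infty$. Rescaling at these points and unwrapping the circle gives a
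non-zero $\tau$-independent solution of the flat equations $Lh=0$, $\Delta\phi=0$
on $\RR\times(\RR^4-\{0\})$, bounded by $C/|x|$. As before, it is a weak solution
across $x=0$. Since the system is elliptic and homogeneous with constant
coefficients, the Fourier transform in $x$ shows that the solution is a
polynomial. As it decays, it vanishes, and this is a contradiction.
\end{proof}

\begin{prop}\label{solve}
There is a $y_0>0$ such that, for all large $N$, all $|y|\leq y_0$ and all
$|a|\leq\frac12$, the equation $\mathscr F(v)=0$ has a smooth solution with
$\|v\|\leq C\eps^2$. For fixed $N$, the numbers $m$ and $b$ are continuous
functions of $(y,a)$. If $b=0$, then $\delta_g^*\omega=0$ and $(g,\psi,\mu)$
solves \eqref{system}.
\end{prop}
\begin{proof}
We have $\|\mathscr F(0)\|\leq C\eps^2$ by Lemma \ref{error}. The pair $(h,\phi)$
has scale-invariant size at most $\|v\|/r$, and $r\geq\eps$. Since the equations
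are of second order, it follows that
$$\|D\mathscr F(v)-D\|\leq C\eps^{-1}\|v\|$$
on a ball $\|v\|\leq c\eps$. If $c$ is small, Lemma \ref{linear} shows that
$v\mapsto v-D^{-1}\mathscr F(v)$ is a contraction of this ball for large $N$. Its
unique fixed point has $\|v\|\leq C\eps^2$, and is smooth by elliptic regularity.

For fixed $N$, the manifolds belonging to nearby values of $(y,a)$ can be
identified by $\Gamma$-equivariant diffeomorphisms depending smoothly on the
parameters. Then $\mathscr F$ depends smoothly on $(y,a)$, and continuity follows
from the implicit function theorem and the uniqueness just noted. The last
assertion is Lemma \ref{gauge}.
\end{proof}

We now compute the leading terms of $b$ and $m$. The first is the force acting on
a black hole, and the second is the effect of the black holes on the eigenvalue.

\begin{prop}\label{leading}
Consider a sequence of these solutions with $N\to\infty$, whose parameters converge
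to $(y,a)$. Then
\begin{equation}\label{force}
\eps^{-2}b\longrightarrow-48\pi^3\,(\partial_1\log u)(q).
\end{equation}
If $y=0$ and $b=0$ for every term of the sequence, then $\eps^{-2}m$ converges to
a negative number.
\end{prop}
\begin{proof}
It suffices to identify the limits along subsequences. By Proposition \ref{solve},
we may assume that $\eps^{-2}(h,\phi,m)$ converges to some $(h_*,\phi_*,m_*)$ in
$C^2_{\rm loc}(X-\mathscr C)$, where $h_*$ and $\phi_*$ are $O(r^{-1})$, with the
corresponding bounds on two derivatives. Then $\eps^{-2}(g-g_y)$ converges to
$$H=\chi(r/r_0)\,r^{-2}(2|d\hat x|^2-4d\hat\tau^2)+h_*~,$$
and $\eps^{-2}\omega$ converges to $\omega_*=\delta h_*$. Let $\GG'$ and $\SC'$ be
the linearizations of $\GG$ and $\SC$ at $(g_y,\psi_y,\mu_y)$, applied to
$(H,\phi_*,m_*)$. Away from $\mathscr C$ we have $\GG'+\delta^*\omega_*=0$ and
$\SC'=0$.

To evaluate these expressions as distributions on $X$, integrate by parts on
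$\{r\geq\rho\}$ and let $\rho\to0$. The boundary has area $O(\rho^3)$. The only
terms that survive pair a first derivative of the $r^{-2}$ term of $H$ with the
principal part of $\GG'$ along $\mathscr C$. These are the same as in the flat
calculation \eqref{source}. Thus
\begin{equation}\label{limit}
\GG'+\delta^*\omega_*=-12\pi^2\,\nu\otimes\nu~\boldsymbol\delta_{\mathscr C},
\qquad\SC'=0,
\end{equation}
where $\nu=\xi/u$ and $\boldsymbol\delta_{\mathscr C}$ is arclength measure on
$\mathscr C$. Here $\delta^*\omega_*=O(r^{-3})$ is an integrable tensor field.

Since the background solves \eqref{system}, linearizing \eqref{bianchi} shows that
$\delta\GG'=0$ as a distribution. Let $W_*=\chi(r/r_0)\partial_1$, supported in the
tube around $q$. This field commutes with $\xi$, so
$(\delta^*W_*)(\nu,\nu)=W_*\log u$. Pairing \eqref{limit} with $\delta^*W_*$
therefore gives
\begin{equation}\label{outerflux}
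\int_X\langle\delta^*\omega_*,\delta^*W_*\rangle\,d\mu
=-24\pi^3\,u(q)\,(\partial_1\log u)(q).
\end{equation}

We now perform the same pairing before passing to the limit. On the corresponding
tube in $M$, let
$$W=\chi(r/r_0)\,\eps^{-1}\nabla^{g_Z}x_1^*,\qquad P={\textstyle\frac12}\mathcal L_Wg.$$
Since $\SC=0$, the tensor $\GG$ is divergence-free, and so
\begin{equation}\label{pairing}
\eps^{-3}\int_M\langle\delta_g^*\omega,P\rangle_g\,d\mu_g
=\eps^{-4}\,b\int_M\langle K,P\rangle_g\,d\mu_g~.
\end{equation}
On compact subsets of $Z$ we have $g=\eps^2(g_Z+O(\eps))$ and
$P=\eps(\kappa+O(\eps))$. The right-hand side is therefore $\eps^{-2}b\,(1+O(\eps))$.

Fix a large $\Lambda$ and a small $\rho$, and split the left-hand side into three
parts. On $Z$, the $1$-form $\omega_Z=\eps^{-1}\omega$ satisfies
$|\omega_Z|+R|\nabla\omega_Z|\leq CR^{-2}$. Since $\delta\kappa=0$, the region
$r\leq\Lambda\eps$ contributes
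$$\int_{R\leq\Lambda}\langle\delta^*\omega_Z,\kappa\rangle\,d\mu_{g_Z}+o(1)
=O(\Lambda^{-2})+o(1).$$
Next, $|\delta_g^*\omega|\leq C\eps^2r^{-3}$ and $|P|\leq C(1+\eps^2r^{-3})$, while
the circle orbits have length $O(\eps)$. So the region $\Lambda\eps\leq r\leq\rho$
contributes at most
$$C\int_{\Lambda\eps}^\rho(1+\eps^2r^{-3})\,dr\leq C(\rho+\Lambda^{-2}).$$
Finally, integrals over $X_N$ are $1/N=2\eps/u(q)$ times the corresponding integrals
over $X$. The contribution of $r\geq\rho$ thus converges to
$$\frac2{u(q)}\int_{r\geq\rho}\langle\delta^*\omega_*,\delta^*W_*\rangle\,d\mu.$$
Let $N\to\infty$, and then let $\Lambda\to\infty$ and $\rho\to0$. Equations
\eqref{outerflux} and \eqref{pairing} now give \eqref{force}.

Suppose next that $y=0$ and $b=0$ throughout. Then $\delta^*\omega_*=0$ by
Proposition \ref{solve}, and \eqref{limit} becomes
$$EH=4\pi^2(g_0-3\nu\otimes\nu)\,\boldsymbol\delta_{\mathscr C},\qquad
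(\Delta+2)\phi_*+\Delta_H't+m_*t=0.$$
Along $\mathscr C$ we have $g_1(\nu,\nu)=9(1-a^2)/(11-9a^2)$. Pair the second
equation with $t$ and apply Lemma \ref{shift}. If $|\mathscr C|$ is the total length
of $\mathscr C$, the result is
\begin{align*}
m_*\int_Xt^2\,d\mu&=2\pi^2|\mathscr C|\,(1-a^2)\big(2-3g_1(\nu,\nu)\big)\\
&=2\pi^2|\mathscr C|\,(1-a^2)\,\frac{9a^2-5}{11-9a^2}~.
\end{align*}
This is negative, since $|a|\leq\frac12$.
\end{proof}

\section{The Main Theorems}\label{proofs}

We now have two parameters, $y$ and $a$, with which to solve the two equations
$b=0$ and $\mu=2$.

\begin{prop}\label{exist}
For each $k\geq1$ and all large $N$, the manifold $M_{k,N}$ carries a solution
$(\hat g,f)$ of \eqref{soliton} with $\lambda=1$, $\Vol(\hat g)\leq C/N$ and
$0<\max f-\min f\leq C/N$.
\end{prop}
\begin{proof}
By Proposition \ref{branch}, we can shrink $y_0$ so that $\mu_y\geq2+\frac12y^2$ for
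$0\leq y\leq y_0$. Since $u^2=11-9t^2$ when $y=0$, we can also arrange that
$(\partial_1\log u)(q)$ has the sign of $-a$ whenever $a=\pm\frac12$ and
$0\leq y\leq y_0$.

Consider the continuous functions $b$ and $\mu=\mu_y+m$ on the rectangle
$[0,y_0]\times[-\frac12,\frac12]$. For all large $N$, they have the following
properties:
\begin{itemize}
\item[(i)] $b<0$ on the side $a=-\frac12$, and $b>0$ on the side $a=\frac12$;
\item[(ii)] $\mu<2$ at every point of the side $y=0$ where $b=0$;
\item[(iii)] $\mu>2$ on the side $y=y_0$.
\end{itemize}
Indeed, a sequence of counterexamples to (i) or (ii) would contradict Proposition
\ref{leading}, while (iii) holds because $|m|\leq C\eps^2$.

Fix such an $N$. By (ii) and compactness, there is a constant $A>0$ for which
$$\mu-2-A\,(y_0-y)\,|b|$$
is negative on the whole side $y=0$. By (iii), it is positive on the opposite side.
In view of (i), the Poincar\'e-Miranda theorem gives a common zero of this function
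and $b$. At this point $b=0$ and $\mu=2$, so $y>0$ by (ii). Propositions \ref{solve}
and \ref{frame} now show that
$$\hat g=e^{y\psi}g,\qquad f={\textstyle\frac32}y\psi$$
is a Ricci soliton with $\lambda=1$. The function $f$ is non-constant, because
$\ell(\psi)=\ell(t)>0$, whereas $\ell$ kills constants.

Finally, $\frac12y^2\leq\mu_y-2=-m\leq C\eps^2$, and $\psi$ is uniformly bounded.
This gives the bound on $f$. The volume bound holds because $\hat g$ is uniformly
equivalent to $\bar g$.
\end{proof}

It remains to identify the manifolds. For $k=1$ they are twisted suspensions of $B$,
in the terminology of \cite{ggr}.

\begin{lem}\label{topology}
The manifold $M=M_{k,N}$ is simply connected, with $H_2(M,\ZZ)\cong\ZZ^{k+1}$. It is
spin for one parity of $N$, and non-spin for the other.
\end{lem}
\begin{proof}
Let $B_k$ be the complement of $k$ disjoint open balls in $B$, and let $T\to B_k$ be
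the disk bundle associated with the circle bundle $X_N\to B$. By construction, $M$ is
the boundary of the $6$-manifold $T$, once its corners have been rounded. Since
$B_k$ has non-empty boundary, $T$ has a handle decomposition with handles of index at
most $3$. Hence $\pi_1(M)\cong\pi_1(T)=1$.

Now $H_2(T)\cong\ZZ^2$, and $H_3(T)\cong\ZZ^{k-1}$ is generated by the boundary
spheres of $B_k$, which lie in $M$. By duality, $H_3(T,M)\cong H^3(T)\cong\ZZ^{k-1}$
and $H_2(T,M)\cong H^4(T)=0$. The homology sequence of the pair thus reduces to
$$0\to\ZZ^{k-1}\to H_2(M)\to H_2(T)\to0.$$
This computes $H_2(M)$. It also shows that $M$ is spin if and only if $T$ is, that is,
if and only if $w_2(B)+Ne=0$ mod $2$, where $e$ is the Euler class of $X\to B$. Since
$X$ is simply connected, $e$ is primitive. Since $X$ is spin, the Gysin sequence shows
that $w_2(B)$ is $0$ or $e$ mod $2$. The claim follows.
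\end{proof}

Barden's theorem \cite{barden} says, in particular, that a smooth compact simply
connected $5$-manifold with torsion-free $H_2$ is determined up to diffeomorphism by
the rank of $H_2$ and by whether it is spin. Each manifold $M$ of Theorem \ref{A} is
therefore diffeomorphic to $M_{k,N}$, where $k=b_2(M)-1$, for all large $N$ of one
parity. Proposition \ref{exist} now proves Theorem \ref{C}.

These solitons are not Einstein, since otherwise $\Delta f$ would be constant, and
hence so would $f$. Tracing \eqref{soliton} shows that they all have average scalar
curvature $5$, so any two that are homothetic have equal volume. As the volumes tend
to zero, there are infinitely many homothety classes. If one of the metrics were
reducible, de Rham's theorem would make $M$ a product of compact simply connected
manifolds of dimensions $2$ and $3$, and we would have $b_2(M)=1$. The metrics are thus
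irreducible. Not being Einstein, they are not locally symmetric, and Berger's theorem
\cite[10.92]{bes} shows that their holonomy is $SO(5)$. This proves Theorem \ref{A}.

Theorem \ref{B} follows on combining Theorem \ref{A} with the results of Hamilton,
Ivey, Koiso and Cao recalled at the outset.

\section{Concluding Remarks}

The weight $3$ in \eqref{action} matters. If the circle instead rotates $\CP_1$ with
weight $p$, then at the equator the factor $2-3g_1(\nu,\nu)$ in the proof of
Proposition \ref{leading} becomes
$$\frac{4-p^2}{p^2+2}~.$$
For $p=1$ this has the wrong sign, and for $p=2$ it vanishes. The third Hirzebruch
surface is thus the first one over which the argument works.

Our method needs at least one black hole, and so cannot reach manifolds with
$b_2\leq1$. In particular, we do not know whether $S^5$ or $S^2\times S^3$ admits a
non-Einstein Ricci soliton. Our examples also have very small volume, and nearly
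constant potential. It would be interesting to know whether a compact $5$-dimensional
soliton can be far from Einstein.

\end{document}
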